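\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}\newcommand{\PP}{\mathbf P}\newcommand{\F}{\mathbf F}
\newcommand{\Gm}{\mathbf G_m}\newcommand{\OO}{\mathcal O}\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}\newcommand{\MGL}{\mathrm{MGL}}\newcommand{\tM}{\widetilde M}
\newcommand{\Map}{\operatorname{Map}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fib}{\operatorname{fib}}\newcommand{\Oi}{\Omega^\infty}\newcommand{\Si}{\Sigma^\infty}
\newcommand{\head}[1]{\vskip .35in\noindent{\bf #1}\par\medskip}
\newcommand{\state}[2]{\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\note}[1]{\medskip\noindent{\bf #1.} }

\begin{document}
\title{ALGEBRAIC TORSORS REPRESENTING TOPOLOGICAL BUNDLES}
\author{Claude}
\date{Autonomous unpublished manuscript}

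\begin{abstract}
We prove an algebraic Oka--Grauert principle for every structure group. Let $X$ be a smooth affine complex variety whose motive is pure Tate, and let $G$ be a connected linear algebraic group. Then each topological principal $G$-bundle on $X$ comes from a Zariski locally trivial algebraic torsor, which is unique up to isomorphism. Behind this is a theorem about the Chern map from the Grassmannian to the cycle space $K(\Z,2)\times\dots\times K(\Z,2r)$, and about its analogue for $BG$. Under a hypothesis on the mod $\ell$ cycle maps of $X$, which many non-cellular varieties satisfy, the algebraic and topological lifting problems for this map are equivalent. On such an $X$ a vector bundle is algebraic as soon as its Chern classes are. We also represent maps into homogeneous spaces by morphisms, and every element of $\pi_n(S^m)$ by a polynomial map of complex quadrics.
\end{abstract}
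\maketitle

\centerline{\bf Table of Contents}
\begin{quote}
0. Introduction\\
1. Recap of Motivic Basics\\
2. The Motive of a Fibration\\
3. The Spaces of Algebraic Cobordism\\
4. Unstable Slices\\
5. Torsion Spaces\\
6. The Main Theorem\\
7. Assembling the Classifying Spaces\\
8. Bundles and Maps
\end{quote}

\head{\S0. Introduction}

The purpose of this paper is to show that on a large class of affine varieties every topological principal bundle is algebraic, and is so in only one way. We start from the space $\mathcal K_{2r}=K(\Z,2)\times\dots\times K(\Z,2r)$, which Lawson [L] realized as a limit of Chow varieties of cycles of codimension $r$. The cycles of degree one form a Grassmannian, and their inclusion $BU(r)\to\mathcal K_{2r}$ is the total Chern class [LM]. Michelsohn [Mi] asked how much of the topology of $\mathcal K_{2r}$ is algebraic, and produced torsion cycles dual to the Steenrod squares. Some other torsion classes are not algebraic [CH]. We put the same question to the {\it fibre} of the Chern map, which carries whatever the cycles of a bundle fail to see, and to the corresponding fibre for any structure group.

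To state the answer, let $X$ be a smooth complex variety. Call $X$ {\it pure Tate} if its integral motive is a finite sum of motives $\Z(i)[2i]$. This holds when $X$ is an affine-space bundle over a smooth variety paved by affine spaces. Affine examples are the idempotent matrices of given rank, all semisimple adjoint orbits, and the quadrics $Q_n=\{z_0^2+\dots+z_n^2=1\}$ for $n$ even.

\state{A}{If $X$ is affine and pure Tate and $G$ is a connected linear algebraic group, then Zariski locally trivial $G$-torsors on $X$ correspond bijectively to topological principal $G$-bundles on $X(\C)$ {\rm(Theorem 8.3)}.}

On the examples just listed the same holds for all torsors under all linear algebraic groups. Thus quadratic spaces over their coordinate rings are classified by real vector bundles, and Azumaya, octonion and Albert algebras are classified by topology alone. For holomorphic bundles on Stein manifolds the analogous statement is Grauert's theorem [G].

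Purity is more than the method needs. For $e=0$ or $1$ consider the condition
$$
\begin{gathered}
H^a(X,\Z/\ell(q))\longrightarrow H^a(X(\C),\Z/\ell)\ \text{ is bijective}\\
\text{for all primes $\ell$, all $q\ge3$ and all $a\le 2q+e$.}
\end{gathered}\eqno{(B_e)}
$$
Pure Tate varieties and smooth projective rational fourfolds satisfy $(B_1)$. The blow-up of $\PP^n$ along any smooth curve satisfies $(B_0)$.

\state{B}{If $X$ satisfies $(B_0)$, then the motivic and the topological spaces of lifts through the Chern map are equivalent {\rm(Theorem 7.3)}. In particular, if $X$ is also affine, a topological vector bundle on $X$ is algebraic if and only if its Chern classes are {\rm(Theorem 8.1)}.}

\state{C}{Every continuous map from an affine pure Tate variety to a homogeneous space $G/H$ of connected linear groups is homotopic to a morphism. So is every continuous map $Q_n\to Q_m$ with $n,m\ge1$ {\rm(Theorems 8.4 and 8.5)}.}

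Some hypothesis is needed in B. The conclusion about Chern classes holds in dimension three [KM], but it fails on certain affine fourfolds [AFH$_1$]. The statement about quadrics answers a question of Wood [W]. Particular classes were represented in [T], [AFH$_3$] and [FH], and particular bundles in [AF] and [AFH$_3$].

For $G=GL_r$ and $X$ cellular, A is Conjecture 5 of Asok, Fasel and Hopkins [AFH$_3$]. The idea of approaching that conjecture through the spaces of algebraic cobordism is Hopkins's (see [AFH$_3$, Remark 6]), and Asok, Bachmann and Hopkins have recently surveyed the subject [ABH$_2$]. We follow this idea, and we claim no priority over their program for vector bundles and spheres in the cellular setting. What we add is that evenness can be discarded on both sides. The space $BG$ may have torsion and odd cohomology, as it does for the spin and exceptional groups, and the motive of $X$ need not be Tate.

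The proof filters a space by weight, with layers that are motivic Eilenberg--MacLane spaces. The central point (Theorem 4.5) is a bound on the degrees of these layers. It comes from the smoothness of the Hilbert scheme of local complete intersections, and it places every obstruction in the range covered by $(B_e)$. The stable prototype of such an argument is Levine's [Le$_3$]. The passage to spaces rests on the Freudenthal theorem and the cellular Whitehead towers of [ABH$_1$], and rational models of the kind used in \S\S7--8 go back to [AFH$_2$].

Our results apply to a projective variety only after it is replaced by an affine-space bundle over it with affine total space. Whether the resulting torsors descend is a separate problem, which we do not touch.

\head{\S1. Recap of motivic basics}

Everything is over $\C$. A {\it space} is a motivic space, and fibres and homotopy sheaves are formed after motivic localization. We use Morel's basic results [Mo]. For $n\ge2$ the sheaves $\pi_n$ are strictly $\A^1$-invariant, so their sections over a smooth local scheme inject into those over its function field. Contraction $(-)_{-1}$ is exact and computes the homotopy sheaves of $\Gm$-loop spaces. The Hurewicz theorem holds.

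Motives are $H\Z$-modules [R\O]. We write $M(Z)$ and $\tM(Z)$ for the motive and reduced motive of $Z$, and $K(A(q),a)=\Oi A(q)[a]$. Sums of motives $\Z(i)[2i]$, or $\Q(i)[2i]$, are called pure Tate. There are no nonzero maps between such summands with different $i$.

\note{1.1. Slices} Let $f_q$ and $s_q=f_q/f_{q+1}$ be the effective covers and slices. They commute with colimits. A spectrum has {\it type} $(c,q)$ if it is $c$-connective in the homotopy $t$-structure and $q$-effective. Such spectra are generated under colimits and extensions by the $\Sigma^{c+q,q}\Si U_+$ with $U$ smooth, and $f_q$ preserves connectivity [B].

The zero slice of the sphere is $H\Z$ [Le$_1$]. Hence slices are motives [P], and $s_qN=s_q(H\Z\wedge N)$ when $N$ is $q$-effective. By [H] and [S], $s_i\MGL=\mathbf L_i(i)[2i]$ with $\mathbf L_i$ free of finite rank and $\mathbf L_0=\Z$. Moreover $f_i\MGL$ is $i$-connective, and the fibre of the unit of $\MGL$ has type $(0,1)$.

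\note{1.2. Weak cellularity} Let $\mathrm L_{c,q}$ be the localization inverting the projections $S^{c+q,q}\times U\to U$ for $U$ smooth. Let $\OO(c,q)$ be the class of pointed spaces which it makes contractible. This is the class $O(S^{c+q,q})$ of [ABH$_1$], where the following facts are proved. Here $c\ge1$.

(a) The classes decrease as $c$ and $q$ grow, and $\OO(c,0)$ consists of the $(c-1)$-connected spaces. The class $\OO(c,q)$ contains $S^{c+q,q}\wedge U_+$ and is closed under colimits and cofibre extensions. Smash products add the indices, and $\mathrm L_{c,q}$ preserves finite products. A connected space $Z$ is $\mathrm L_{c,q}$-local if and only if $\pi_i(Z)_{-q}=0$ for $i\ge c$.

(b) If the fibre and base of a fibre sequence lie in $\OO(c,q)$, so does the total space. The functor $\Omega$ carries $\OO(c+1,q)$ into $\OO(c,q)$.

(c) $\Si$ carries $\OO(c,q)$ to spectra of type $(c,q)$, and $\Oi$ carries these to $\OO(c,q)$.

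(d) If $Z\in\OO(c,q)$ with $c,q\ge2$, the fibre of $Z\to\Oi\Si Z$ lies in $\OO(c+1,q+1)$. This is a weakening of the Freudenthal theorem of [ABH$_1$], whose estimate is $(\min(2c-1,c+q-1),\,2q)$.

\state{LEMMA 1.3}{A simply connected space $Z\in\OO(1,q)$ lies in $\OO(2,q)$.}

\pf The map $Z\to Z'=\mathrm L_{2,q}Z$ is inverted by $\mathrm L_{2,0}$ and by $\mathrm L_{1,q}$. So $Z'$ is simply connected and lies in $\OO(1,q)$. By the criterion in 1.2(a) it is also $\mathrm L_{1,q}$-local, hence contractible. \qed

\note{1.4. Eilenberg--MacLane spaces} The following is due to Voevodsky [V$_1$]. For $n\ge1$ we have $\tM(K(\Z(n),2n))=\bigoplus_{d\ge1}M_d$. Here $M_d$ is the reduced motive of the $d$-th reduced symmetric power of $S^{2n,n}$, and it is compact. For a prime $\ell$, the motive $M_d\otimes\F_\ell$ is a sum of motives $\F_\ell(i)[j]$ with
$$i\ \ge\ \sum_t d_t\,(n+t(\ell-1)),$$
where $d=\sum d_t\ell^t$ is the $\ell$-adic expansion. Rationally, $M_d\otimes\Q=\Q(nd)[2nd]$ and $\tM(K(\Z(n),2n-1))\otimes\Q=\Q(n)[2n-1]$. Finally, the complex realization of $K(\Z(n),2n)$ is $K(\Z,2n)$.

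\medskip
We write $Z(\C)$ for the realization of $Z$. Realization preserves colimits and finite products.

\state{LEMMA 1.5}{{\rm(a)} Realization preserves fibre sequences with connected base.

{\rm(b)} If $Z\in\OO(c,q)$, then $Z(\C)$ is $(c+q-1)$-connected.

{\rm(c)} If $q\ge1$, $D$ is a perfect complex of abelian groups and $N=D(q)[2q]$ is $1$-connective, then $(\Oi N)(\C)\simeq\Oi D[2q]$.}

\pf For (a), the total space and the base are the bar constructions of $\Omega B$ acting on the fibre and on a point, where $B$ is the base. For (b), realization takes $\mathrm L_{c,q}$-equivalences to equivalences for the nullification of $S^{c+q}$. For (c), use (a) to pass from $\Z(q)[2q]$ to $\Z(q)[a]$ and $\Z/m(q)[a]$ for all $a>q$. The motive $N$ is a finite sum of these. \qed

\head{\S2. The motive of a fibration}

\note{Definition 2.1} An effective motive $M$ lies in $\T$ if each slice has the form $s_iM=D_i(i)[2i]$ with $D_i$ a perfect complex of abelian groups. It lies in $\T_e$ if moreover each $D_i$ can be chosen to consist of free groups in homological degrees $\le e$. Equivalently, $H_j(D_i)=0$ for $j>e$ and $H_e(D_i)$ is free. We say {\it through weight $m$} when these conditions are imposed only for $i\le m$.

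\medskip
Both classes are closed under extensions and retracts. The classes $\T$ and $\T_0$ are closed under tensor products, as one sees by filtering one factor by its slices.

\state{LEMMA 2.2}{Let $M\in\T$ and let $A$ be an abelian group.

{\rm(a)} If $M\in\T_e$ through weight $i$, then $\Hom(M,A(i)[2i+j])=0$ for $j>e$.

{\rm(b)} If $M\in\T_e$ through weight $i-1$ and $j\ge e$, then every map $D_i\to A[j]$ is the $i$-th slice of a map $M\to A(i)[2i+j]$.}

\pf Maps to shifts of $A(i)$ depend only on $M/f_{i+1}M$. In (a) this is a finite extension of motives $\Z(a)[2a+b]$ with $b\le e$, and $H^s(\C,A(t))=0$ for $s>2t$. In (b) the obstruction to extending from $s_iM$ to $M/f_{i+1}M$ lies in $\Hom(M/f_iM,A(i)[2i+j+1])$, which vanishes by (a). \qed

\state{LEMMA 2.3}{Let $F\to E\to B$ be a fibre sequence of pointed spaces with $B$ connected. Put $\Lambda=M(\Omega B)$, and assume that $\bar\Lambda=\tM(\Omega B)$ is $1$-effective.

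{\rm(a)} $M(F)$ has a decreasing filtration by the $i$-effective motives $\Phi^i=f_i\Lambda\otimes_\Lambda M(F)$, $i\ge0$, with $\Phi^i/\Phi^{i+1}\simeq s_i\Lambda\otimes M(E)$.

{\rm(b)} If $\tM(F)$ is $q$-effective, so is $\tM(B/E)$, and $\Sigma F\to B/E$ induces an equivalence on the $q$-th slices of the reduced motives.

{\rm(c)} If $\Omega B$ is connected and $M(E)\to M(B)$ is a rational equivalence, then $\tM(F)\otimes\Q=0$.}

\pf The bar construction gives $M(E)=\Z\otimes_\Lambda M(F)$ and $M(B)=\Z\otimes_\Lambda\Z$. The $i$-effective motives form a tensor ideal among effective motives. Hence $f_i$ and $s_i$ lift to effective modules over any effective algebra, compatibly with restriction of scalars. The map of right $\Lambda$-modules $s_i\Lambda\to s_i\Lambda\otimes_\Lambda\Z$ has $(i+1)$-effective fibre $s_i\Lambda\otimes_\Lambda\bar\Lambda$. Applying $s_i$, we see that the module $s_i\Lambda$ is restricted along the augmentation $\Lambda\to\Z$. Therefore $s_i\Lambda\otimes_\Lambda M(F)\simeq s_i\Lambda\otimes M(E)$, which proves (a).

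Let $V=\tM(\Sigma F)$, the cofibre of the $\Lambda$-linear map $M(F)\to\Z$. There is a triangle
$$\bar\Lambda\otimes_\Lambda V\longrightarrow V\longrightarrow\Z\otimes_\Lambda V=\tM(B/E).$$
In (b) the first term is $(q+1)$-effective. In (c) the last term vanishes rationally and $\bar\Lambda$ is $1$-connective. So if $V\otimes\Q$ is $c$-connective it is $(c+1)$-connective, and hence it is zero. \qed

\state{COROLLARY 2.4}{Keep the hypotheses of Lemma 2.3.

{\rm(a)} If $\Lambda$ and $M(E)$ lie in $\T$, or in $\T_0$, through weight $m$, so does $M(F)$.

{\rm(b)} If $M(B)\in\T_0$, then $\Lambda\in\T_0$.}

\pf Part (a) is immediate from 2.3(a). For (b), apply 2.3(a) to $*\to B\to B$. Note that $s_0M(B)=\Z$, and that $s_mM(*)=0$ for $m\ge1$. It follows that $s_m\Lambda[1]$ is a finite extension of the motives $s_m(s_i\Lambda\otimes M(B))$ with $i<m$. Now induct on $m$. \qed

\state{LEMMA 2.5}{$M(K(\Z(n),2n))\in\T$ for $n\ge1$.}

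\pf Write $s_iM_d=R(i)[2i]$. By 1.4 the map to $R$ from the constant complex $D_i=R(\operatorname{Spec}\C)$ is an equivalence after tensoring with any prime field. So it is an equivalence.

Maps from $M_d$ to constant complexes are the same as maps from $D_0$. As $M_d$ is compact, $D_0$ is perfect. Then $f_1M_d$ is compact, and we may untwist and repeat. Thus each $M_d$ lies in $\T$.

If $M_d$ has a nonzero slice in weight $w$, the bounds in 1.4 and the inequality $\ell^t\le2^{t(\ell-1)}$ give $d\le w2^w$. So finitely many $d$ contribute to each slice. \qed

\note{Note 2.6} For $n\ge2$ this motive is not in $\T_0$. Indeed the operation $Sq^3$, which detects the first torsion cycle of [Mi], would violate 2.2(a). This is why we shall resolve by cobordism and not by cycle spaces.

\head{\S3. The spaces of algebraic cobordism}

Put $W_n=\Oi\Sigma^{2n,n}\MGL$ for $n\ge1$.

\state{LEMMA 3.1}{$M(W_n)$ is a retract of a motive built from motives of smooth varieties by iterated filtered colimits.}

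\pf The space $W_n$ is a retract of $W=\Oi(\MGL\wedge\PP^n_+)$. Let $\HH(S)$ be the groupoid of finite syntomic $S$-schemes $Z$ equipped with a map to $\PP^n$. It is a commutative monoid under disjoint union. By [EHKSY, \S\S3--4], $W$ is the motivic localization of the group completion of $\HH$.

The map from the Hilbert scheme of finite local complete intersections in $\A^\infty$ to the stack of finite syntomic schemes is an $\A^1$-equivalence on affine schemes, and it remains so after base change [EHKSY, \S3.5]. So the degree $d$ part of $\HH$ is motivically equivalent to the colimit over $N$ of the schemes
$$\{Z\subset\A^N\text{ a local complete intersection of length }d,\ \ Z\to\PP^n\}.$$
These are smooth, since the deformations of such pairs are unobstructed.

Let $p\in\HH(\C)$ be a point mapping to a base point of $\PP^n$. It remains to show that $M(W)$ is the telescope of $M(\HH)$ under addition of $p$. We apply the group completion theorem to the stalks of $\operatorname{Sing}^{\A^1}\HH$. It then suffices to check that, for $R$ henselian local, each $Z\in\HH(R)$ is a summand of an element $\A^1$-homotopic to a multiple of $p$. For this we use an idea from [BEHKSY].

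As $Z$ is semilocal, it maps into an affine space in $\PP^n$ containing the base point. So we may assume that the map is constant. Write $Z=\operatorname{Spec}R[x_1,\dots,x_N]/I$. The module $I/I^2$ is free, say on $g_1,\dots,g_N$. Choose monic polynomials $h_i(x_i)\in I$, and put $u_i=g_i+h_i^t$, where $t\ge2$ is so large that $u_i$ has leading form $x_i^{m_i}$. Since $I=(u)+I^2$, the scheme $Z$ is open and closed in $V(u)$. The equations
$$(1-s)u_i+s\,(x_i-1)(x_i-2)\cdots(x_i-m_i)=0,\qquad 1\le i\le N,$$
have the same leading forms. They therefore define a finite syntomic scheme over $R[s]$, which joins $V(u)$ to a multiple of $p$. \qed

\state{PROPOSITION 3.2}{$M(W_n)\in\T_0$.}

\pf Put $E_i=\Oi\Sigma^{2n,n}f_i\MGL\in\OO(1,n+i)$. There is a fibre sequence
$$E_i\longrightarrow K(\mathbf L_i(n+i),2n+2i)\longrightarrow\Oi\Sigma^{2n+1,n}f_{i+1}\MGL,$$
and the loop space of its base is $E_{i+1}$. Fix $m$. For large $i$, $M(E_i)\in\T$ through weight $m$. By 2.4(a), 2.5 and descending induction, the same holds for $E_0=W_n$. Hence $M(W_n)\in\T$.

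Suppose inductively that $M(W_n)\in\T_0$ through weight $i-1$. Let $v:D_i\to\F_\ell[j]$ with $j>0$. By 2.2(b), $v$ is the $i$-th slice of a map $u:M(W_n)\to\F_\ell(i)[2i+j]$. Extend $u$ to $M(W)$ by the retraction. The motive $s_iM(W_n)$ is compact, and $s_i$ preserves filtered colimits. By Lemma 3.1, the map $s_iM(W_n)\to s_iM(W)$ therefore factors through the $i$-th slice of a map $M(U)\to M(W)$ with $U$ smooth. But $H^{2i+j}(U,\F_\ell(i))=0$, so $v=0$. As $D_i$ is perfect and $\ell$ and $j>0$ are arbitrary, $M(W_n)\in\T_0$ through weight $i$. \qed

\medskip
For an $\MGL$-module $N$ write $\bar N=H\Z\wedge_{\MGL}N$.

\state{THEOREM 3.3}{If $N$ is an $\MGL$-module of type $(2,2)$ with $\bar N\in\T_0$, then $M(\Oi N)\in\T_0$.}

\pf As $\bar N$ is $2$-connective, we may take its complex $D_a$ to consist of finitely generated free groups $D_{a,j}$ in degrees $-j$, where $0\le j\le a-2$. Put
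$$P^j=\bigoplus_{a\ge j+2}D_{a,j}\otimes\Sigma^{2a-j,a}\MGL.$$
This module has type $(2,2)$. The sum is also a product, since the connectivity of the terms tends to infinity. By 3.2 and 2.4(b), $M(\Omega^jW_a)\in\T_0$ for $j\le a-2$. Only finitely many factors affect a given slice, so $M(\Oi P^j)\in\T_0$.

We construct triangles $N^{j+1}\to N^j\to P^j$, with $N^0=N$, such that the slices of $\bar N^j$ are the subcomplexes of the $D_a$ in degrees $\le-j$. Suppose $N^j$ is given, so that $\bar N^j\in\T_{-j}$. By 2.2(b), the projection onto the top term in weight $a$ is the $a$-th slice of a map $\bar N^j\to D_{a,j}(a)[2a-j]$. We lift this to an $\MGL$-linear map $N^j\to D_{a,j}\otimes\Sigma^{2a-j,a}\MGL$ through the slice tower of $\MGL$, which converges by 1.1. The obstructions lie in the groups
$$\Hom\bigl(\bar N^j,\ (D_{a,j}\otimes\mathbf L_i)(a+i)[2a+2i-j+1]\bigr),$$
which vanish by 2.2(a). These lifts define $N^j\to P^j$, and its fibre $N^{j+1}$ has the required slices.

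Each $N^j$ is $1$-connective and effective. The lowest slice of an effective $\MGL$-module agrees with that of its reduction, so $N^j$ is $(j+2)$-effective. Fix $m$. For large $j$, $M(\Oi N^j)\in\T_0$ through weight $m$ by 1.2(c). Now descend on $j$, applying 2.4(a) to $\Oi N^j\to\Oi P^j\to\Oi(N^{j+1}[1])$. \qed

\head{\S4. Unstable slices}

\state{LEMMA 4.1}{Let $Z\in\OO(2,q)$ with $q\ge2$. The fibres of $Z\to\Oi s_q\tM(Z)$ and of $Z\to\Oi(\MGL\wedge Z)$ lie in $\OO(2,q+1)$.}

\pf By 1.1, the maps from $\Si Z$ to $s_q\tM(Z)$ and to $\MGL\wedge Z$ have fibres of type $(2,q+1)$. Factor through $\Oi\Si Z$ and apply 1.2(b)--(d). \qed

\medskip
For $Z\in\OO(2,2)$ we may therefore define spaces $Z_q\in\OO(2,q)$ by
$$Z_2=Z,\qquad\sigma_qZ=s_q\tM(Z_q),\qquad Z_{q+1}=\fib(Z_q\to\Oi\sigma_qZ).\eqno{(4.2)}$$
Write $\sigma_qZ=R(q)[2q]$, and let $\Pi_{q,j}(Z)$ be the $j$-th homotopy sheaf of the effective motive $R$. It vanishes for $q+j<2$. Otherwise
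$$\Pi_{q,j}(Z)=\pi_{q+j-1}\bigl(\fib(Z_{q+1}\to Z_q)\bigr)_{-q}.\eqno{(4.3)}$$
We say that $Z$ has {\it height} $\le e$ if $\sigma_qZ\in\T_e$ for all $q$. Equivalently, the sheaves $\Pi_{q,j}(Z)$ are constant and finitely generated, they vanish for $j>e$, and they are free for $j=e$.

\state{LEMMA 4.4}{{\rm(a)} If $N$ has type $(2,2)$, the $\Pi_{q,j}(\Oi N)$ are the homotopy sheaves of $(s_qN)(-q)[-2q]$.

{\rm(b)} A fibre sequence $F\to E\to B$ of spaces in $\OO(2,2)$ induces long exact sequences
$$\cdots\to\Pi_{q,j+1}(B)\to\Pi_{q,j}(F)\to\Pi_{q,j}(E)\to\Pi_{q,j}(B)\to\cdots.$$
In particular, if $B$ has height $\le e$, then $F$ has height $\le e$ if and only if $E$ does. If $F$ and $E$ have height $\le0$, then $B$ has height $\le1$.}

\pf Let $V\in\OO(1,q)$. Then $\Si V$ is $q$-effective, so $\Map_*(V,\Oi\sigma_iZ)$ is contractible for $i<q$. Hence $\Map_*(V,Z_q)\simeq\Map_*(V,Z)$. So $Z_q\to Z$ is the universal map to $Z$ from a space in $\OO(1,q)$, and it is functorial in $Z$.

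The space $\Oi f_qN$ has this universal property for $\Oi N$, and (a) follows from (4.3). The fibre of $E_q\to B_q$ lies in $\OO(1,q)$ by 1.2(b), and it has the universal property for $F$. So $F_q\to E_q\to B_q$ is a fibre sequence. Compare the sequences for $q+1$ and $q$, and use (4.3) and the exactness of contraction. The last assertions are read off from the long exact sequence. \qed

\state{THEOREM 4.5}{If $Z\in\OO(2,2)$ and $M(Z)\in\T_0$, then $Z$ has height $\le0$.}

\pf Put $Z^0=Z$, and define
$$B^k=\Oi(\MGL\wedge Z^k),\qquad Z^{k+1}=\fib(Z^k\to B^k).$$
By Lemma 4.1, $Z^k\in\OO(2,k+2)$. If $M(Z^k)\in\T_0$, then $M(B^k)\in\T_0$ by Theorem 3.3, and so $M(Z^{k+1})\in\T_0$ by Corollary 2.4. Thus all the $M(Z^k)$ lie in $\T_0$.

The slice $s_q(\MGL\wedge Z^k)$ is a finite extension of the motives $\mathbf L_i\otimes s_{q-i}\tM(Z^k)(i)[2i]$. So $B^k$ has height $\le0$ by 4.4(a). For fixed $q$, the sheaves $\Pi_{q,j}(Z^k)$ vanish once $k+2>q$. Descend on $k$, using the exact sequences of 4.4(b). \qed

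\head{\S5. Torsion spaces}

Call a pointed space, or a spectrum, {\it torsion} if its reduced motive vanishes rationally. Over $\C$ rational spectra are rational motives [CD], so a torsion spectrum has torsion homotopy sheaves. We show that a torsion space of high weight is invisible on varieties of low dimension. The stable step is modelled on [Le$_2$] and [Le$_3$].

\state{LEMMA 5.1}{Let $N$ be a torsion spectrum of type $(0,q)$ with $q\ge0$, and let $k/\C$ be finitely generated of transcendence degree $d$. Then $\pi_n(N)(k)=0$ for $n<q-d-1$.}

\pf It suffices to prove, for {\it every} $N$ of type $(0,q)$ and every $m\ge1$, that
$$\pi_n(N/m)(k)=0\qquad\text{for }n<q-d.\eqno{(5.2)}$$
This property is stable under colimits and extensions.

First take $N=M(P)(q)[q]$, with $P$ smooth and projective of dimension $r$. By duality the group is $H^{2r+q-n}(P_k,\Z/m(r+q))$. In the coniveau spectral sequence, a point $x$ of codimension $c$ contributes $H^{2r+q-n-2c}(k(x),\Z/m(r+q-c))$. This injects into Galois cohomology by the norm residue theorem [V$_2$], and $k(x)$ has cohomological dimension at most $d+r-c$. A nonzero contribution therefore forces $n\ge q-d+(r-c)\ge q-d$.

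For $U$ smooth, a normal crossings compactification exhibits $M(U)$ as an extension of motives $M(P)(c)[c]$ with $c\ge0$. Hence (5.2) holds for $H\Z\wedge N$ whenever $N$ has type $(0,q)$. It then holds for the slices $s_jN$ with $j\ge q$, since $s_jN$ has type $(0,j)$ and is a retract of $H\Z\wedge s_jN$.

For general $N$ we may assume that $N=\Sigma^{q,q}\Si U_+$, so that $N/m$ is compact. Levine's theorem [Le$_2$] says that for a compact spectrum over $\C$ the slice filtration on $\pi_n(-)(k)$ is finite. This proves (5.2). \qed

\state{LEMMA 5.3}{If $F$ is a torsion space and $N$ is a $2$-connective torsion spectrum, then the fibre of any pointed map $F\to\Oi N$ is torsion.}

\pf The stalks of $\Omega\Oi N$ are connected infinite loop spaces with torsion homotopy groups, so they are rationally acyclic. Now $F$ is the bar construction for the action of $\Omega\Oi N$ on the fibre. Hence $F$ and the fibre have the same rational motive. \qed

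\state{PROPOSITION 5.4}{Let $F\in\OO(2,q)$ be torsion, with $q\ge2$, and let $X$ be smooth of dimension $d$. Then $\pi_n(F)$ vanishes on the small Nisnevich site of $X$ for $n<q-d-1$.}

\pf Put $F^0=F$ and $F^{i+1}=\fib(F^i\to\Oi\Si F^i)$. By 1.2(d) and Lemma 5.3, $F^i$ is torsion and lies in $\OO(2+i,q)$. For a field $k$, the group $\pi_n(F)(k)$ therefore has a finite filtration by subquotients of the groups $\pi_n(\Si F^i)(k)$. These vanish in the stated range by Lemma 5.1. Sections over a connected \'etale $X$-scheme inject into those over its function field. \qed

\head{\S6. The main theorem}

We first make the tower (4.2) of a fibre into a tower of principal fibrations over the base.

\state{LEMMA 6.1}{Let $Y\to K$ be a map of pointed connected spaces with $\tM(\Omega K)$ $1$-effective and with fibre $F\in\OO(2,q)$, $q\ge2$. There is a factorization $Y\to K^+\to K$ in which $K^+$ is the fibre of a map $K\to\Oi(\sigma_qF[1])$ and $Y\to K^+$ has fibre $F_{q+1}$. Moreover $K^+$ is connected and $\tM(\Omega K^+)$ is $1$-effective.}

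\pf By 2.3(b), $\tM(K/Y)$ is $q$-effective with lowest slice $\sigma_qF[1]$. The projection onto this slice gives a map $K\to\Oi(\sigma_qF[1])$ together with a null-homotopy on $Y$. Let $K^+$ be its fibre, which is connected because $\sigma_qF$ is $2$-connective.

The induced map $F\to\Oi\sigma_qF$ is adjoint to the composite $\Sigma F\to K/Y\to\Oi(\sigma_qF[1])$. By 2.3(b) it is the map in (4.2), so $Y\to K^+$ has fibre $F_{q+1}$. Finally, 2.3(a) applied to $\Omega K^+\to\Omega K\to\Oi\sigma_qF$ gives $s_0M(\Omega K^+)=s_0M(\Omega K)$. \qed

\state{THEOREM 6.2}{Let $e$ be $0$ or $1$. Let $Y\to K$ be a map of pointed connected spaces with $\tM(\Omega K)$ $1$-effective. Suppose that its fibre $F$ lies in $\OO(2,3)$, is torsion, and has height $\le e$. Then for every smooth variety $X$ satisfying $(B_e)$ the square
$$\begin{CD}\Map(X,Y)@>>>\Map(X(\C),Y(\C))\\@VVV@VVV\\ \Map(X,K)@>>>\Map(X(\C),K(\C))\end{CD}\eqno{(6.3)}$$
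is homotopy cartesian.}

\pf Starting from $K_3=K$, Lemma 6.1 gives spaces $K_q$ under $Y$ and fibre sequences
$$F_q\to Y\to K_q,\qquad\qquad K_{q+1}\to K_q\to\Oi(\sigma_qF[1]).$$
By 1.5(a) these remain fibre sequences after realization. By Lemma 5.3 and induction, every $F_q$ and every $\sigma_qF$ is torsion.

Since $F$ has height $\le e$, the groups $\Pi_{q,j}(F)$ are finite, and they vanish for $j\ge e$. So $\sigma_qF[1]$ is a finite extension of motives $N=\Z/\ell(q)[2q+j]$ with $j\le e$. For such $N$, compare the mapping spectrum from $M(X)$ to $N$ with its topological counterpart. By $(B_e)$ the comparison is bijective on $\pi_a$ for $a\ge0$. It is injective on $\pi_{-1}$, because the motivic cohomology of $X$ vanishes in degrees above $2q$. These two properties pass to extensions. By 1.5(c), realization therefore induces an equivalence on $\Map(X,\Oi(\sigma_qF[1]))$. It follows that (6.3) is cartesian for each map $K_{q+1}\to K_q$, and hence for $K_q\to K$.

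It remains to replace $K_q$ by $Y$. Let $d=\dim X$. As $K_q$ is connected, the pull-back of $Y$ along any map $X\to K_q$ is Nisnevich locally a product with fibre $F_q$. By Proposition 5.4 its stalks on $X$ are $(q-d-2)$-connected. The Nisnevich site of $X$ has homotopy dimension at most $d$, so the space of sections is $(q-2d-2)$-connected. Thus the connectivity of $\Map(X,Y)\to\Map(X,K_q)$ tends to infinity with $q$. The same is true after realization, by 1.5(b), since $X(\C)$ has the homotopy type of a finite complex. \qed

\head{\S7. Assembling the classifying spaces}

For a connected reductive group $G$, let $BG$ be the motivic localization of the Nisnevich classifying space. Its realization is the classifying space of $G(\C)$. In this section the derived group of $G$ is always simply connected. Lemma 7.1 will show that $\pi_0$ of $G$ is then a torus, so that $\Omega BG\simeq G$ by [Mo].

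Theorem 4.5 does not apply to $BG$ in general. We shall apply it to two auxiliary spaces, built from the Bruhat cells of codimension at most one.

\state{LEMMA 7.1}{Let $G$ be semisimple and simply connected. Then $G\in\OO(1,2)$ and $M(G)\in\T_0$. There is an open neighborhood $U\in\OO(1,2)$ of the identity such that $G/U\in\OO(2,2)$ and $M(\Sigma U)\in\T_0$.}

\pf Let $B^\pm$ be opposite Borel subgroups with maximal torus $T$. The cell $B^-wB^+$ has codimension $l(w)$ and is the product of $T$ with an affine space. By homotopy purity, $M(G)$ is an extension of the motives $M(T)(l(w))[2l(w)]$, so it lies in $\T_0$. Let $U$ be the union of the cells with $l(w)\le1$. Then $G/U$ is an iterated cofibre extension of Thom spaces of bundles of rank at least two, so it lies in $\OO(2,2)$.

The simple coroots identify $T$ with $\Gm^n$. Let $L_i\supset T$ be the Levi subgroup of the $i$-th simple root. The open set $U_i=B^-L_iB^+$ is the product of $L_i$ with an affine space. The $U_i$ cover $U$, and any two of them meet in the open cell. So $U$ is the homotopy pushout of the $n$ maps $T\to L_i$.

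The quotient $L_i\to L_i/SL_2=\Gm^{n-1}$ is a product bundle with fibre $SL_2\simeq S^{3,2}$. Thus $U$ is $\mathrm L_{1,2}$-equivalent to the homotopy pushout $V_n$ of the $n$ projections $\Gm^n\to\Gm^{n-1}$. Now $V_1$ is a point, and $V_n$ is the pushout of
$$V_{n-1}\times\Gm\longleftarrow\Gm^{n-1}\times\Gm\longrightarrow\Gm^{n-1}.$$
By induction, $V_n$ is $\mathrm L_{1,2}$-equivalent to the join $\Sigma(\Gm^{n-1})\wedge\Gm$. This is a wedge of spheres $S^{j+1,j}$ with $j\ge2$. Hence $U$, and then $G$, lies in $\OO(1,2)$.

In particular $\tM(U)$ is $2$-effective. The motive $M(U)$ is an extension of $M(T)$ and copies of $M(T)(1)[2]$, whose slices of weight $\ge2$ lie in $\T_{-1}$. So $\tM(U)\in\T_{-1}$, and $M(\Sigma U)\in\T_0$. \qed

\state{PROPOSITION 7.2}{If $G$ is semisimple and simply connected, then $BG$ lies in $\OO(2,2)$ and has height $\le1$. The space $BSL_r$ has height $\le0$.}

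\pf Consider $\Sigma U\to\Sigma G\to BG$. The cofibre of the composite is built from $\Sigma(G/U)$ and the spaces $\Sigma^kG^{\wedge k}$ with $k\ge2$. So this cofibre lies in $\OO(3,2)$, and $BG\in\OO(2,2)$. By the Hurewicz theorem, $\Sigma U\to BG$ is onto on $\pi_2$. Its fibre $P$ is therefore simply connected.

The fibre sequence $G\to P\to\Sigma U$ shows that $P\in\OO(1,2)$, so $P\in\OO(2,2)$ by Lemma 1.3. By 2.4(a), $M(P)\in\T_0$. Theorem 4.5 now gives height $\le0$ for both $P$ and $\Sigma U$. By 4.4(b), $BG$ has height $\le1$. Finally $M(BSL_r)$ is pure Tate, so Theorem 4.5 applies to $BSL_r$ directly. \qed

\state{THEOREM 7.3}{Let $G$ be connected and reductive with simply connected derived group $G'$. There are characteristic classes
$$c:BG\longrightarrow K=\prod_iK(\Z(d_i),2d_i),$$
finite in number, such that {\rm(6.3)} is homotopy cartesian for every smooth $X$ satisfying $(B_1)$. If $G=GL_r$ or $SL_r$, one may take the Chern classes for $c$, and $(B_0)$ suffices.}

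\pf The rational Chow ring of the flag variety of $G'$ is generated by divisors. The Leray--Hirsch argument then makes $M(BG')\otimes\Q$ a summand of $M(BT)\otimes\Q$, where $T$ is a maximal torus of $G'$. So $M(BG')\otimes\Q$ is pure Tate.

We compute $\sigma_2(BG')=s_2\tM(BG')$. The group $\Pi_{2,j}(BG')$ vanishes for $j<0$ by connectivity, and for $j>1$ by 7.2. For $j=1$ it is free and rationally zero, hence zero. Thus $\sigma_2(BG')=A(2)[4]$ with $A$ finitely generated. Realizing (4.2) and using Lemma 1.5, we find $A=\pi_4(BG'(\C))$, which is free.

Put $S=G/G'$, a torus. The map $BG\to BS$ has fibre $BG'$, and we apply Lemma 6.1 to it. The $k$-invariant lies in $H^5(BS,A(2))=0$. We obtain a map $BG\to BS\times K(A(2),4)$ with fibre $(BG')_3$.

The ring $H^*(BG'(\C),\Q)$ is polynomial, and it is generated by Chern classes of representations of $G$. Choose integral polynomials in these classes, of weights $d_i\ge3$, which complete a basis of $H^4$ to a system of free generators. Together with the previous map they define $c:BG\to K=BS\times K'$. For $GL_r$ and $SL_r$ the Chern classes are such a choice.

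The fibre $F$ of $c$ is the fibre of the map $(BG')_3\to\prod_{d_i\ge3}K(\Z(d_i),2d_i)$. Since $K(\Z(d),2d-1)\in\OO(2,3)$ for $d\ge3$, we have $F\in\OO(2,3)$.

The space $F$ is also the fibre of $BG'\to K'$. On rational motives this is a map between pure Tate motives which is an isomorphism after realization. So it is an isomorphism, and $F$ is torsion by 2.3(c). By 7.2 and 4.4, $F$ has height $\le1$, and it has height $\le0$ if $G'=SL_r$. Since $\tM(\Omega K)$ is $1$-effective, Theorem 6.2 applies. \qed

\head{\S8. Bundles and maps}

We return to actual torsors and morphisms by means of [AHW]. For $X$ smooth affine and $G$ connected reductive, $[X,BG]$ is the set of isomorphism classes of Nisnevich locally trivial $G$-torsors. Also, every motivic homotopy class of maps from $X$ to $G$, or to $Q_m$, contains a morphism. On a smooth complex variety a generically trivial $G$-torsor is Zariski locally trivial [CTO], so the two kinds of local triviality agree.

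\state{THEOREM 8.1}{Let $X$ be smooth and affine and satisfy $(B_0)$. Let $\xi$ be a topological complex vector bundle of rank $r$ on $X(\C)$, and let $\gamma_i\in CH^i(X)$, $1\le i\le r$, have cycle classes $c_i(\xi)$. Then there is an algebraic vector bundle with Chern classes $\gamma_i$ which is topologically isomorphic to $\xi$.}

\pf The data determine a point of the homotopy pull-back in (6.3) for the Chern map of $GL_r$. Apply Theorem 7.3. \qed

\note{Note 8.2} Condition $(B_e)$ depends only on $M(X)$, and it can be checked on summands. The group $H^a(\C,\Z/\ell(q))$ is $\Z/\ell$ for $a=0\le q$ and is zero otherwise. So pure Tate varieties satisfy $(B_1)$.

For $Z$ smooth and $q\ge\dim Z$, the mod $\ell$ cycle map in weight $q$ is bijective in all degrees [V$_2$]. Hence $M(Z)(j)[2j]$ satisfies $(B_1)$ when $\dim Z+j\le3$. By the blow-up formula and weak factorization, so does every smooth projective rational fourfold. Likewise $M(C)(j)[2j]$ satisfies $(B_0)$ for every smooth curve $C$ and every $j\ge0$. This covers blow-ups of $\PP^n$ along curves, flag bundles over curves, and the odd quadrics, whose reduced motives are twists of $\tM(\Gm)$.

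\state{THEOREM 8.3}{Let $X$ be a smooth affine pure Tate variety.

{\rm(a)} For every connected linear algebraic group $G$, realization is a bijection from isomorphism classes of Zariski locally trivial $G$-torsors on $X$ to isomorphism classes of topological principal $G$-bundles on $X(\C)$.

{\rm(b)} Suppose that $X(\C)$ is simply connected and that $X$ contains a nonempty open set $C\times\A^m$ with $C$ a curve. Then for every linear algebraic group $G$, realization is a bijection from isomorphism classes of all $G$-torsors to those of topological principal $G$-bundles.}

\pf (a) Suppose first that $G$ is as in Theorem 7.3. We have $CH^i(X)=H^{2i}(X(\C),\Z)$, and the odd cohomology of $X(\C)$ vanishes. So the bottom map of (6.3) is bijective on $\pi_0$, and its target has trivial fundamental groups. Its homotopy fibres are therefore nonempty and connected. The same then holds for the top map, which is thus bijective on $\pi_0$ and onto on $\pi_1$.

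Any connected reductive $G$ is a central quotient $\widetilde G/S$, where $S$ is a torus and $\widetilde G$ is as in Theorem 7.3. We have $H^2_{\rm Nis}(X,S)=0$ and $H^3(X(\C),\Z)=0$. So in both categories the set of $G$-bundles is the quotient of the set of $\widetilde G$-bundles by the action of the group of $S$-bundles. These groups agree, because $\operatorname{Pic}X=H^2(X(\C),\Z)$. Finally, since $X$ is affine, dividing a connected linear group by its unipotent radical changes neither classification.

(b) Let $G$ be connected and reductive. Over a field of characteristic zero, every $G$-torsor on the affine line is extended from the field [RR]. Applying this $m$ times, we see that the generic fibre of a $G$-torsor on $X$ is extended from $\C(C)$. It is therefore trivial, by Steinberg's theorem. So every torsor is Zariski locally trivial, and (a) gives the result for all connected groups. In general, all $\pi_0(G)$-covers of $X$ are trivial. Hence in both categories the $G$-bundles are the $G^0$-bundles modulo the action of $\pi_0(G)$. \qed

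\medskip
The hypotheses of (b) hold for semisimple orbits, which contain an open affine space. They also hold for $Q_{2n}$ with $n\ge1$, which contains $\Gm\times\A^{2n-1}$. For example, if $G$ is connected, the $G$-torsors on $Q_{2n}$ are in bijection with $\pi_{2n-1}(G(\C))$.

\state{THEOREM 8.4}{Let $X$ be a smooth affine pure Tate variety, and let $H\subset G$ be connected linear algebraic groups. Every continuous map $f:X(\C)\to(G/H)(\C)$ is homotopic to a morphism.}

\pf Suppose first that $H$ is trivial. We may assume that $G$ is reductive. Since $\operatorname{Pic}G$ is finite and $H^2(X(\C),\Z)$ is torsion-free, $f$ lifts to the group $\widetilde G$ above. The surjectivity on $\pi_1$ found in the proof of 8.3 shows that the lift comes from $[X,\widetilde G]$, and hence from a morphism.

In general, $f$ amounts to a topological $H$-bundle with a trivialization of the induced $G$-bundle. By 8.3(a) the $H$-bundle is algebraic, and the induced $G$-torsor is algebraically trivial. An algebraic trivialization gives a morphism $g:X\to G/H$. The two trivializations differ by a continuous map $h:X(\C)\to G(\C)$, so $f=h\cdot g$. Now deform $h$ to a morphism. \qed

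\state{THEOREM 8.5}{For all $n,m\ge1$, every element of $\pi_n(S^m)$ is represented by a polynomial map $Q_n\to Q_m$.}

\pf We have $Q_{2k-1}\simeq S^{2k-1,k}$ and $Q_{2k}\simeq S^{2k,k}$ by [ADF], and $X=Q_n$ satisfies $(B_0)$. For $m\ge4$ the space $Y=Q_m$ lies in $\OO(2,2)$, and it has height $\le0$ by Theorem 4.5. We shall find $Y\to K$ such that (6.3) is cartesian and its bottom map is onto on $\pi_0$. The top map is then onto on $\pi_0$, as required.

If $m=2k-1\ge5$, take $K=K(\Z(k),2k-1)$. The fibre is $Y_{k+1}$, which has height $\le0$ and is torsion by 1.4 and 2.3(c). So Theorem 6.2 applies. The map $H^{2k-1}(X,\Z(k))\to H^{2k-1}(S^n,\Z)$ is onto, since its target vanishes unless $n=m$.

If $m=2k\ge4$, put $K_0=K(\Z(k),2k)$, and let $K$ be the fibre of the squaring map $K_0\to K(\Z(2k),4k)$. The fundamental class of $Y$ lifts to $K$, since $H^{4k}(Y,\Z(2k))=0$. The fibre $F$ of $Y\to K$ is the fibre of a map $Y_{k+1}\to K(\Z(2k),4k-1)$. So $F$ lies in $\OO(2,3)$ and has height $\le0$.

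By 1.4 and 2.3(a), $M(K)\otimes\Q$ is the fibre of a map of pure Tate motives
$$M(K_0)\otimes\Q\longrightarrow M(K_0)(2k)[4k]\otimes\Q.$$
As $K(\C)$ is rationally a $2k$-sphere, this fibre is $\Q\oplus\Q(k)[2k]$. So $Y\to K$ is an equivalence on rational motives. Thus $F$ is torsion by 2.3(c), and Theorem 6.2 applies.

The only nonzero homotopy groups of $K(\C)$ are infinite cyclic, in degrees $2k$ and $4k-1$. For $n=2k$, every class in $H^{2k}(X,\Z(k))$ lifts to $K$. For $n=4k-1$, all classes come from maps of $X$ to the fibre $K(\Z(2k),4k-1)$ of $K\to K_0$. This gives the required surjectivity.

For $m=3$ we have $Q_3=SL_2$. Looping the square of Theorem 7.3 for $SL_2$ gives a cartesian square for $Q_3\to K(\Z(2),3)$, and we conclude as in the odd case. For $m=2$ and $n\ge3$, compose with the Hopf map $Q_3=SL_2\to SL_2/\Gm=Q_2$. The case $n=m=2$ is contained in Theorem 8.4. The case $n=m=1$ is given by the power maps of $\Gm$, and in the remaining cases the group is zero. \qed

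\head{References}
{\small
\begin{itemize}
\item[{[ABH$_1$]}] A. Asok, T. Bachmann, M. J. Hopkins, {\it On $\PP^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.
\item[{[ABH$_2$]}] A. Asok, T. Bachmann, M. J. Hopkins, {\it Algebraic vs.\ analytic: a survey}, arXiv:2607.26190.
\item[{[ADF]}] A. Asok, B. Doran, J. Fasel, {\it Smooth models of motivic spheres and the clutching construction}, IMRN (2017).
\item[{[AF]}] A. Asok, J. Fasel, {\it Algebraic vs.\ topological vector bundles on spheres}, arXiv:1402.4156.
\item[{[AFH$_1$]}] A. Asok, J. Fasel, M. J. Hopkins, {\it Obstructions to algebraizing topological vector bundles}, arXiv:1506.08111.
\item[{[AFH$_2$]}] A. Asok, J. Fasel, M. J. Hopkins, {\it Localization and nilpotent spaces in $\A^1$-homotopy theory}, arXiv:1909.05185.
\item[{[AFH$_3$]}] A. Asok, J. Fasel, M. J. Hopkins, {\it Algebraic vector bundles and $p$-local $\A^1$-homotopy theory}, arXiv:2008.03363.
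\item[{[AHW]}] A. Asok, M. Hoyois, M. Wendt, {\it Affine representability results in $\A^1$-homotopy theory}, I, Duke Math. J. 166 (2017); II, Geom. Topol. 22 (2018).
\item[{[B]}] T. Bachmann, {\it The generalized slices of Hermitian K-theory}, J. Topol. 10 (2017).
\item[{[BEHKSY]}] T. Bachmann, E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, {\it On the infinite loop spaces of algebraic cobordism and the motivic sphere}, \'Epijournal G\'eom. Alg\'ebrique 5 (2021).
\item[{[CD]}] D.-C. Cisinski, F. D\'eglise, {\it Triangulated categories of mixed motives}, Springer, 2019.
\item[{[CH]}] Y. Chen, W. Hu, {\it Chow groups of symmetric products of projective spaces}, arXiv:2610.20239.
\item[{[CTO]}] J.-L. Colliot-Th\'el\`ene, M. Ojanguren, {\it Espaces principaux homog\`enes localement triviaux}, Publ. Math. IH\'ES 75 (1992).
\item[{[EHKSY]}] E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, {\it Modules over algebraic cobordism}, arXiv:1908.02162.
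\item[{[FH]}] J. Fasel, W. Hornslien, {\it Exotic Hopf maps, weight shifting and applications to vector bundles}, arXiv:2604.12541.
\item[{[G]}] H. Grauert, {\it Analytische Faserungen \"uber holomorph-vollst\"andigen R\"aumen}, Math. Ann. 135 (1958).
\item[{[H]}] M. Hoyois, {\it From algebraic cobordism to motivic cohomology}, J. reine angew. Math. 702 (2015).
\item[{[KM]}] N. Mohan Kumar, M. P. Murthy, {\it Algebraic cycles and vector bundles over affine three-folds}, Ann. of Math. 116 (1982).
\item[{[L]}] H. B. Lawson, {\it Algebraic cycles and homotopy theory}, Ann. of Math. 129 (1989).
\item[{[LM]}] H. B. Lawson, M.-L. Michelsohn, {\it Algebraic cycles, Bott periodicity, and the Chern characteristic map}, Proc. Sympos. Pure Math. 48 (1988).
\item[{[Le$_1$]}] M. Levine, {\it The homotopy coniveau tower}, J. Topol. 1 (2008).
\item[{[Le$_2$]}] M. Levine, {\it Convergence of Voevodsky's slice tower}, Doc. Math. 18 (2013).
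\item[{[Le$_3$]}] M. Levine, {\it A comparison of motivic and classical stable homotopy theories}, J. Topol. 7 (2014).
\item[{[Mi]}] M.-L. Michelsohn, {\it Algebraic cycles representing cohomology operations}, arXiv:1606.05617.
\item[{[Mo]}] F. Morel, {\it $\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, 2012.
\item[{[P]}] P. Pelaez, {\it Multiplicative properties of the slice filtration}, Ast\'erisque 335 (2011).
\item[{[RR]}] M. S. Raghunathan, A. Ramanathan, {\it Principal bundles on the affine line}, Proc. Indian Acad. Sci. Math. Sci. 93 (1984).
\item[{[R\O]}] O. R\"ondigs, P. A. \O stv\ae r, {\it Modules over motivic cohomology}, Adv. Math. 219 (2008).
\item[{[S]}] M. Spitzweck, {\it Relations between slices and quotients of the algebraic cobordism spectrum}, Homology Homotopy Appl. 12 (2010).
\item[{[T]}] F.-J. Turiel, {\it Complex polynomial representation of $\pi_{n+1}(S^n)$ and $\pi_{n+2}(S^n)$}, arXiv:math/0702324.
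\item[{[V$_1$]}] V. Voevodsky, {\it Motivic Eilenberg--MacLane spaces}, Publ. Math. IH\'ES 112 (2010).
\item[{[V$_2$]}] V. Voevodsky, {\it On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. 174 (2011).
\item[{[W]}] R. Wood, {\it Polynomial maps of affine quadrics}, Bull. London Math. Soc. 25 (1993).
\end{itemize}}
\end{document}
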